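\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amsthm}
\newcommand{\helper}{\mathcal{H}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\hcost}{hcost}
\DeclareMathOperator{\vcost}{vcost}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\stream}{stream}
\newcommand{\para}[1]{\medskip \noindent{\bf #1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Verifying Graph Connectivity with Less than One Bit per Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Protocols in which an untrusted helper certifies a property of a graph
usually begin by sending a label for every vertex. We ask whether this is
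necessary when two players each hold part of an $n$-vertex graph and wish to
know if it is connected. It is not: the Merlin--Arthur communication
complexity of connectivity is $O(n(\log\log n)^3/\log n)=o(n)$ bits, where the
previous bound was $O(n\log n)$. The labels are never sent, but are defined by
short local computations whose consistency is checked algebraically. For
bipartiteness and $s$-$t$ connectivity we reach the same cost with a single
message between the players. We also give an explicit function whose
streaming complexity no helper can lower by more than a polylogarithmic
factor, even a helper who sees the future. This solves an open problem of
Thaler.
\end{abstract}

\section{Introduction}
Large graphs are seldom kept in one place. Their edges are gathered at
different sites or arrive over time, and the work of analyzing them is often
passed to a service with more resources than the owners of the data. The
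owners then need evidence that the answers are right, and the evidence should
cost less than solving the problem themselves.

Two closely related models capture this situation. In an \emph{annotated data
stream}, a small-space verifier reads the input together with a message from
an untrusted helper \cite{CCMT,CMT}. In \emph{Merlin--Arthur (MA)
communication}, the input is divided between two players, who receive the
helper's message and then communicate to check it \cite{BFS}. The second
model supplies the lower bounds for the first. Help can be very effective in
both: for set disjointness it lowers the cost from $\Theta(n)$ bits to about
$\sqrt n$ \cite{AW}.

Connectivity has been a conspicuous exception. Without a helper, one player
can send the other a spanning forest in $O(n\log n)$ bits, and to our
knowledge no protocol with a helper has done better. The natural certificate
gives each vertex a parent or a rank, and so is as long as the forest. Even
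the certificates for bipartiteness and disconnectedness spend a bit on every
vertex. Chakrabarti \cite{P80} asked whether the Merlin--Arthur complexity of
connectivity is $o(n)$. In the other direction, Thaler \cite{survey} asked for
an explicit streaming problem on which even a \emph{prescient} helper, who
knows the whole stream in advance, gives no polynomial saving. He suggested
connectivity and bipartiteness as candidates.

In this paper we address both questions. Our graph protocols resemble those of Cormode,
Mitzenmacher and Thaler \cite{CMT}. They reduce a graph property to local
conditions on vertex labels, and use fingerprints to enforce those conditions
for a verifier that cannot store the labels. We observe that the labels need
not even be \emph{sent}. It is enough that each of them could be computed from
a short seed and a few probes to the graph.

\para{Relationship to Other Work.}
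The deterministic communication complexity of connectivity is
$\Theta(n\log n)$ \cite{HMT}. Zhang \cite{Zhang} recently proved the same
bound for nondeterministic protocols, improving on Raz and Spieker \cite{RS}.
Thus a helper is useless unless the check is randomized. Annotation protocols
for connectivity and related problems appear in \cite{CCMT,CMT,CCGT,CGT}, and
all have total cost at least $n$. The lower bound of $\Omega(\sqrt n)$ for
disjointness \cite{Klauck} carries over to connectivity. When the graph is the
\emph{symmetric difference} of the players' edge sets, one-way protocols for
connectivity and bipartiteness need $\Omega(n)$ bits \cite{Thaler}. That
bound, and related ones in \cite{CCGT,GS}, rely on the helper not being
prescient.

We borrow several tools. The polynomial check comes from \cite{LFKN,AW}, and
its use to evaluate one low-degree computation on many inputs follows Williams
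\cite{Williams}. Hitting the $k$ nearest neighbors of every vertex is a
standard device for shortest paths \cite{ACIM}. That a verifier who sees
further can use shorter labels is known in distributed computing
\cite{OPR,FFHPP}. In our setting, however, the players cannot afford to carry
out the local computations, and no affordable neighborhood is large enough to
determine a rank for every vertex. Our protocols overcome these two obstacles.

\para{Our Contributions.}
Throughout, let
\[ \mu(n)=\frac{n(\log\log n)^3}{\log n}. \]
Our main result (Section~\ref{sec:sim}) is a Merlin--Arthur protocol that
decides connectivity with $O(\mu(n))$ bits of annotation and $O(n/\log^2 n)$
bits of communication. It has perfect completeness. The total cost remains
$o(n)$ if the players exchange only $O((\log\log n)^2)$ messages.

We first develop a simpler method that needs just one message between the
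players (Section~\ref{sec:direct}). At the same cost, it decides bipartiteness
and $s$-$t$ connectivity, and certifies that a graph is disconnected. It also
certifies that a graph is connected if the helper is first shown $O(\log n)$
random bits, as in the model of Gur and Raz \cite{GR}.

The question in \cite{P80} is written with the symbol $\mathrm{MA}^{\to}$,
which usually denotes one-way protocols, so we are explicit about scope. We
answer it in the standard MA model, and in the one-way model with these
initial random bits. For one-way protocols without them, our bound for
certifying a connected graph is $O(n(\log\log n)^2)$. This improves on
$O(n\log n)$ but is not $o(n)$, and that case remains open.

Finally, Section~\ref{sec:immune} solves Thaler's problem as posed. We give a
total function on $m=\Theta(s^2)$ bits that has a streaming algorithm with
space $O(s\log s)$, but for which every prescient protocol has total cost
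$\Omega(s/\sqrt{\log s})$.

\section{Model and Definitions}
Alice holds a graph $G_A$ and Bob holds a graph $G_B$, both undirected and on
the vertex set $[n]=\{1,\dots,n\}$. The input graph is $G=G_A\cup G_B$. A
helper $\helper$ who knows both graphs sends one message, the
\emph{annotation}, to Bob. Alice and Bob then communicate, using shared random
coins that $\helper$ has not seen, and Bob either outputs an answer or
rejects. Local computation is free. The usual MA model also shows the
annotation to Alice, which we will not need.

A protocol is \emph{valid} for a function $f$ if, on every input,
\begin{enumerate}
\item some annotation makes Bob output $f(G)$ with probability $1$, and
\item no annotation makes Bob output a wrong answer with probability above
$1/3$.
\end{enumerate}
It \emph{certifies} a property if the first condition is required only of
graphs with the property. We write $\hcost$ for the length of the annotation
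and $\vcost$ for the communication between the players. An $(h,v)$ protocol
has $\hcost=O(h)$ and $\vcost=O(v)$. \emph{All costs are in bits.} A protocol
is \emph{one-way} if the players' communication is a single message from
Alice. Bob always rejects an annotation that does not have the prescribed
form.

Logarithms are binary and $n$ is sufficiently large. Set
\[
\ell=\lceil\log(n+1)\rceil,\qquad
k_0=\left\lfloor\frac{\log n}{24\log\ell}\right\rfloor .
\]
Vertices are written as nonzero $\ell$-bit strings, and $0$ means ``no
vertex.'' We use an integer parameter $k$ with $2\le k\le k_0$, so that
$\ell^{24k}\le n$ and $4k+2\le\ell$.

\subsection{Polynomial Fingerprints}
Our fingerprints are evaluations of polynomials at a random point of a prime
field $\F_p$. Given $R<p$, let $L_1,\dots,L_R$ be the polynomials of degree
$R-1$ with $L_r(r)=1$ and $L_r(r')=0$ for $r'\in[R]\setminus\{r\}$. Recall
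that every function $\{0,1\}^a\to\F_p$ agrees with a multilinear polynomial,
its \emph{multilinear extension}, of degree at most $a$. We denote this
extension by a tilde, and apply it coordinatewise to vector-valued functions.

\begin{lemma}[\cite{LFKN,AW}]\label{lem:poly}
Suppose the input and the annotation so far determine a polynomial
$P\in\F_p[t]$ of degree at most $d\le p/10$, and the players have a procedure
by which Bob learns $P(\xi)$ for any given $\xi$. Then the claim
$\sum_{r=1}^R P(r)=0$ can be certified with $d+1$ further field elements of
annotation and one run of the procedure. A false claim is accepted with
probability at most $1/10$.
\end{lemma}
\begin{proof}
$\helper$ sends a polynomial $P'$ of degree at most $d$, meant to be $P$. Bob
checks that $\sum_r P'(r)=0$ and that $P'(\xi)=P(\xi)$ for a uniformly random
$\xi\in\F_p$. If the claim is false and the first check passes, then
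$P'\ne P$, and the two agree in at most $d$ points.
\end{proof}

\subsection{Landmarks}
Alice fixes a permutation $\alpha$ of $[n]$ whose cycles are the components of
$G_A$, and Bob likewise fixes $\beta$ for $G_B$. The vertices reachable from
$u$ along the arcs $w\to\alpha(w)$ and $w\to\beta(w)$ are exactly those in
$u$'s component of $G$. A \emph{probe} at $w$ reads the pair
$(\alpha(w),\beta(w))$.

Run breadth-first search from $u$ along these arcs, taking $\alpha$ before
$\beta$. Stop when $k$ vertices have been removed from the queue and probed,
or when the queue is exhausted. Let $B(u)$ list the removed vertices in order,
beginning with $u$. We call $u$ and its component \emph{large} if $|B(u)|=k$,
which holds exactly when the component has at least $k$ vertices. Otherwise
they are \emph{small}, and $B(u)$ is the whole component.

\begin{definition}
Let $C\subseteq[n]$ be a set of \emph{landmarks}. Define $\lead(u)$ to be the
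first landmark in $B(u)$, or $0$ if there is none. A \emph{link} is a pair
$e=(u,\gamma)$, where $\gamma$ is one of the two symbols $\alpha,\beta$. Its
\emph{ends} are $\tail(e)=\lead(u)$ and $\head(e)=\lead(\gamma(u))$.
\end{definition}

There are $2n$ links. Given $C$, computing $\lead(u)$ takes at most $k$
probes, and computing both ends of a link takes at most $2k$. Whatever $C$ is,
the nonzero ends of $(u,\gamma)$ lie in the component of $u$. Our soundness
arguments rest on this fact. An honest helper chooses $C$ as follows.

\begin{lemma}\label{lem:landmarks}
Let $K=n(1+\ln k)/k$. There is a set $C$ of at most $K$ landmarks such that
$\lead(u)\ne0$ for every large $u$. Moreover, the landmarks of each large
component can be arranged in a rooted tree so that every non-root $c$ has a
link $e_c$ whose tail is $c$ and whose head is the parent of $c$.
\end{lemma}
\begin{proof}
Pick each vertex independently with probability $(\ln k)/k$, and then add
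every large $u$ for which nothing in $B(u)$ was picked. A vertex is added with
probability at most $1/k$, so the expected size is at most $K$. Fix an outcome
of at most this size.

Let $c,c'$ be landmarks in one large component, and take a walk along arcs
from $c$ to $c'$. Each step is a link, and the head of one step is the tail of
the next. Since $\lead(c)=c$ and $\lead(c')=c'$, the links make the landmarks
of the component into a strongly connected digraph. Take a spanning tree
directed toward any root.
\end{proof}

Note that $n/k\le K\le n$. Hence a set of at most $K$ elements from a universe
of size at most $3n$ can be written in $K\log(3en/K)+1=O(K\log k)$ bits. In
particular, this is the cost of a set of landmarks or a set of links. Naming
the \emph{ends} of those links would cost much more.

\section{Directly Checking Implicit Labels}\label{sec:direct}
In this section $k=k_0$, so $K\log k=O(\mu(n))$. A \emph{local test} is a
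deterministic procedure that makes at most $4k$ probes and returns an integer
of absolute value at most $n^3$. It is known to Bob and may depend on the
annotation. The next lemma takes the place of the Consistent Labels lemma of
\cite{CMT}.

\begin{lemma}[Local Tests]\label{lem:local}
Given at most $n^3$ local tests, there is a one-way
$(n^{5/6}\ell^3,\;n/\ell^2)$ protocol certifying that their outputs sum to
zero, with soundness error at most $1/10$. Alice's message does not depend on
the tests.
\end{lemma}
\begin{proof}
Pad each test to make exactly $q=4k$ probes. As Bob knows $\beta$, he can
regard each test as a decision tree that queries $\alpha$. A leaf is reached
exactly when $q$ equations $\alpha(w_1)=a_1,\dots,\alpha(w_q)=a_q$ hold. Its
indicator is therefore a product of $q\ell$ factors $x$ or $1-x$, where each
$x$ is a bit of the table of $\alpha$.

Divide this table into $\ell^5$ blocks of $\lceil n/\ell^5\rceil$ entries,
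padding with zeros. The \emph{type} of a leaf is the sequence of blocks
containing $w_1,\dots,w_q$. There are $R=\ell^{5q}\le n^{5/6}$ types, which we
number $1,\dots,R$. Let $Y_r$ be the bit vector obtained by concatenating the
$q$ blocks named by type $r$. Add up the indicators of all leaves of type $r$
in all the tests, each multiplied by the output at that leaf. The result is
$\Psi_r(Y_r)$, for a polynomial $\Psi_r$ of degree at most $q\ell$ that Bob
knows. The total output of the tests is $\sum_r\Psi_r(Y_r)$.

Choose a prime $p\in(n^6,2n^6)$, so that the total is zero if and only if it
is zero modulo $p$. Define
\[
Y(t)=\sum_{r=1}^R L_r(t)\,Y_r,\qquad
P(t)=\sum_{r=1}^R L_r(t)\,\Psi_r(Y(t)).
\]
Then $P(r)=\Psi_r(Y_r)$ and $\deg P\le R(q\ell+1)\le n^{5/6}\ell^2$. Alice
sends $Y(\xi)$, from which Bob computes $P(\xi)$. This message has
$q\ell\lceil n/\ell^5\rceil$ field elements of $O(\ell)$ bits each, for a
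total of $O(n/\ell^2)$ bits. Now apply Lemma~\ref{lem:poly}.
\end{proof}

In particular, Bob can verify many local conditions at once, by letting each
test return $1$ if its condition fails and $0$ otherwise.

\subsection{Warmup: Cuts}
To exhibit a cut, $\helper$ colors only the landmarks. Every large vertex
inherits the color of its lead.

\begin{lemma}\label{lem:cuts}
Suppose Bob has a list of at most $n$ pairs of vertices. There is a one-way
$(\mu(n),\,n/\ell^2)$ protocol with the following guarantees. If the
components of $G$ can be $2$-colored so that each listed pair gets two
different colors, then $\helper$ can make Bob accept with certainty. If some
listed pair is connected, then Bob accepts with probability at most $1/10$.
\end{lemma}
\begin{proof}
$\helper$ sends a set $C$ of at most $K$ landmarks and a coloring
$\chi:C\to\{0,1\}$. Bob uses Lemma~\ref{lem:local} to verify these conditions,
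each of which takes at most $2k$ probes.
\begin{itemize}
\item[(a)] For each link $(u,\gamma)$: if $u$ is large, both ends are nonzero
and have the same color.
\item[(b)] For each listed pair $(s,t)$: if both are large, their leads are
nonzero and have different colors. Otherwise, $t\notin B(s)$.
\end{itemize}
An honest helper takes $C$ from Lemma~\ref{lem:landmarks} and colors each
landmark like its component, which satisfies every condition. Conversely, (a)
makes $\chi(\lead(u))$ constant on each large component. A listed pair inside
a large component then violates (b). So does a pair inside a small component,
because that component equals $B(s)$.
\end{proof}

\subsection{Joins}
The matching certificate in the other direction shows that a set of vertices
can be joined up in pairs.

\begin{lemma}\label{lem:joins}
Suppose Bob knows a set $D\subseteq[n]$. There is a one-way
$(\mu(n),\,n/\ell^2)$ protocol certifying that every component of $G$ contains
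an even number of vertices of $D$, with soundness error at most $1/10$.
\end{lemma}
\begin{proof}
$\helper$ sends a set $C$ of landmarks and a set $W$ of links, each of size at
most $K$. It also sends nonnegative integers $(z_c)_{c\in C}$ with sum at most
$2n$. Written in unary, these form a string of length at most $3n$ with $|C|$
separators, so they too can be encoded in $O(K\log k)$ bits. For $c\in C$ put
\[
x_c=|\{u\in D: u\text{ large},\ \lead(u)=c\}|
+|\{e\in W:\tail(e)=c\}|+|\{e\in W:\head(e)=c\}|.
\]
Bob verifies that
\begin{equation}\label{eq:join}
|\{u\text{ small}: |B(u)\cap D|\text{ is odd}\}|
+|\{u\text{ large}:\lead(u)=0\}|+\|x-2z\|_2^2=0 .
\end{equation}
The vector $x$ is a sum of at most $2n$ vectors, one for each element of $D$
or $W$. Each has $\ell_1$-norm at most $2$ and is determined by $2k$ probes.
So $\|x-2z\|_2^2$ expands into at most $(2n+1)^2$ inner products, each
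determined by $4k$ probes and of absolute value at most $16n^2$. Thus
Lemma~\ref{lem:local} applies.

Suppose \eqref{eq:join} holds. Its three terms are nonnegative, so each is
zero. The first handles the small components. Let $X$ be a large component. By
the second term, a link $(u,\gamma)$ has both ends in $C\cap X$ if $u\in X$,
and it has neither there otherwise. Hence
$|D\cap X|\equiv\sum_{c\in C\cap X}x_c\pmod 2$, and this sum is even by the
third term.

For completeness, $\helper$ takes the trees of Lemma~\ref{lem:landmarks} and
works upward from the leaves, putting $e_c$ in $W$ exactly when this is needed
to make $x_c$ even. By the congruence above, $x_c$ is then even at each root
as well. Landmarks in small components have $x_c=0$. Finally $z=x/2$ has sum
at most $(n+2K)/2\le 2n$.
\end{proof}

\subsection{Paths, Bipartiteness, and Connectivity}
\begin{theorem}\label{thm:oneway}
There are valid one-way $(\mu(n),\,n/\log^2 n)$ protocols for $s$-$t$
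connectivity and for bipartiteness. A one-way protocol of the same cost
certifies that $G$ is disconnected.
\end{theorem}
\begin{proof}
For $s\ne t$, $\helper$ states whether they are connected. It proves a
positive answer by Lemma~\ref{lem:joins} with $D=\{s,t\}$, and a negative
answer by Lemma~\ref{lem:cuts}. Alice sends the same message in both cases. To
prove $G$ disconnected, $\helper$ names two vertices in different components
and uses Lemma~\ref{lem:cuts}.

For bipartiteness we pass to the double cover, as in \cite{AGM}. Its vertex
set is $[n]\times\{0,1\}$, and each edge $\{u,w\}$ of $G$ gives the two edges
$\{(u,i),(w,1-i)\}$. Each player can build his or her part of it. The graph
$G$ has an odd cycle if and only if $(u,0)$ is connected to $(u,1)$ for some
$u$. In that case $\helper$ names $u$ and uses Lemma~\ref{lem:joins}. If
instead $G$ has a proper $2$-coloring $\phi$, then
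$(u,i)\mapsto\phi(u)\oplus i$ is constant on the components of the cover and
separates all pairs $((u,0),(u,1))$. Apply Lemma~\ref{lem:cuts} to these
pairs.
\end{proof}

\begin{theorem}\label{thm:onewayconn}
There is a valid one-way $(n(\log\log n)^2,\,n/\log^2 n)$ protocol for
connectivity. If $\helper$ is shown $O(\log n)$ of the shared coins before
writing the annotation, the $\hcost$ falls to $O(\mu(n))$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:oneway} handles negative answers. For a connected graph,
$\helper$ sends the set $C$ and the links $e_c$ of Lemma~\ref{lem:landmarks},
together with the ends of each link. This takes
$O(K\ell)=O(n(\log\log n)^2)$ bits. Bob checks that the claimed pairs of ends
form a spanning tree on $C$. By Lemma~\ref{lem:local} he verifies that they
are the true ends and that every vertex has a nonzero lead. Together these
facts imply that $G$ is connected.

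For the second claim, Naor and Naor \cite{NN} generate from $O(\log n)$ coins
a set $D_0\subseteq[n]$ such that $|D_0\cap X|$ is odd with probability at
least $0.45$, for each fixed nonempty $X$. Obtain $D$ from $D_0$ by toggling
vertex $1$ if necessary to make $|D|$ even. Show three independent such sets
to $\helper$, and run Lemma~\ref{lem:joins} on each with hidden coins. If $G$
is connected, all three claims are true. Otherwise fix a component $X$ that
avoids vertex $1$. All three sets meet $X$ evenly with probability at most
$0.55^3$, so Bob is fooled with probability at most $0.55^3+0.1<1/3$.
\end{proof}

\section{Simulating Adaptive Algorithms}\label{sec:sim}
We now return to a helper who sees no coins. The first protocol of
Theorem~\ref{thm:onewayconn} is expensive because it names the ends of every
link. We would like to name only one landmark in every $\ell$, and to verify
that chains of links lead from one named landmark to the next. Such a chain
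involves up to $2k\ell$ probes, far too many for Lemma~\ref{lem:local}.

The remedy has two parts. First, we simulate the algorithm that finds the ends
of a link on a fingerprint of $R$ links at once. Each probe multiplies the
degree by $\ell^3$, which is affordable for $2k$ probes. Second, $\helper$
sorts the links into $R$ \emph{rows} so that each chain stays within a row.
The ends of all links in a row are then available side by side. Following a
chain only requires \emph{multiplying} these polynomials, so its length
contributes only a linear factor to the degree. A row number takes just
$O(\log\log n)$ bits.

\begin{theorem}[Simulation]\label{thm:sim}
Suppose Bob knows a set $C$ of landmarks, $R<p$ lists of $g$ links each, and
polynomials $\Psi_1,\dots,\Psi_R$ over $\F_p$ of degree at most $\Delta$ in
$2\ell g$ variables. Let $E_r\in\{0,1\}^{2\ell g}$ consist of the ends of the
links in list $r$. Then these data and the input determine a polynomial $P$ of
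degree at most $R(\Delta\sqrt n+1)$ with $P(r)=\Psi_r(E_r)$ for all
$r\in[R]$. For any $\xi\in\F_p$, Bob can learn $P(\xi)$ using $4k$ messages
that contain $4kg\ell$ field elements in total.
\end{theorem}
\begin{proof}
Write a link as a string $z\in\{0,1\}^{\ell+1}$, and pad the algorithm that
computes its ends to make exactly $q=2k$ probes. Its execution has the form
\[
w_i=A_i(z,y_1,\dots,y_{i-1}),\qquad y_i=(\alpha(w_i),\beta(w_i))
\qquad(1\le i\le q),
\]
and its output is $A_{q+1}(z,y_1,\dots,y_q)\in\{0,1\}^{2\ell}$. The functions
$A_i$ describe the algorithm's next move given the answers so far. They depend
on $C$ but not on $\alpha$, so Bob knows them. Set $A_i$, $\alpha$ and $\beta$
to zero on strings where they are undefined. For $z\in\F_p^{\ell+1}$, run the
same recurrence with multilinear extensions:
\[
w_i=\tilde A_i(z,y_1,\dots,y_{i-1}),\qquad
y_i=(\tilde\alpha(w_i),\tilde\beta(w_i)),\qquad
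Q(z)=\tilde A_{q+1}(z,y_1,\dots,y_q).
\]
If $z$ encodes a link, every intermediate value is the same as before, so
$Q(z)$ gives its ends.

Each $\tilde A_i$ has at most $2\ell(q+1)\le\ell^2$ variables, and
$\tilde\alpha$ and $\tilde\beta$ have $\ell$. By induction, the coordinates of
$y_i$ are polynomials in $z$ of degree at most $\ell^{3i}$. Those of $Q$
therefore have degree at most $\ell^{6k+2}\le\ell^{12k}\le\sqrt n$.

Let $z_{r,j}$ encode the $j$th link of list $r$, and define
\[
z_j(t)=\sum_{r=1}^R L_r(t)\,z_{r,j},\qquad
P(t)=\sum_{r=1}^R L_r(t)\,\Psi_r\big(Q(z_1(t)),\dots,Q(z_g(t))\big).
\]
This polynomial has the stated values and degree. To evaluate it at $\xi$, Bob
runs the recurrence on the $g$ points $z_j(\xi)$ in parallel. At step $i$ he
sends the $g$ points $w_i\in\F_p^\ell$ to Alice, and she returns the $g$
values $\tilde\alpha(w_i)\in\F_p^\ell$. He can compute everything else
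himself.
\end{proof}

To keep chains within rows, we cut the tree of landmarks into small pieces.

\begin{lemma}\label{lem:pieces}
Given a tree on $C$ with root $c_0$, there is a set $S\subseteq C$ of
\emph{hubs}, with $c_0\in S$ and $|S|\le1+|C|/\ell$, and a partition of
$C\setminus\{c_0\}$ into pieces of size at most $\ell$, with the following
property. For each $c\ne c_0$, the path from $c$ up to, but excluding, its
nearest proper ancestor in $S$ lies in a single piece.
\end{lemma}
\begin{proof}
Process the tree from the leaves upward. On reaching $c$, let $T(c)$ be the
set of proper descendants $d$ of $c$ with no hub strictly between $d$ and $c$.
Make $c$ a hub if $|T(c)|\ge\ell$ or $c=c_0$. For a hub $c$, the set $T(c)$
consists of the vertices whose nearest proper ancestor in $S$ is $c$. These
sets are disjoint, which gives the bound on $|S|$.

Form one piece for each child $c'$ of a hub: the piece is $\{c'\}$ if $c'$ is
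itself a hub, and $\{c'\}\cup T(c')$ otherwise. In the second case
$|T(c')|<\ell$. A vertex $c\ne c_0$ belongs to the piece of $c'$ exactly when
$c'$ is the last vertex on the path in the statement. So the pieces form a
partition, and all vertices of that path share a piece.
\end{proof}

\begin{theorem}\label{thm:main}
For integers $2\le k\le k_0$ and $\ell\le R\le n^{1/4}$, there is a protocol
certifying that $G$ is connected, with $4k$ messages between the players and
\[
\hcost=O\!\left(\frac{n\log k\,\log R}{k}\right),\qquad
\vcost=O\!\left(\frac{n\log^4 n}{R}\right).
\]
\end{theorem}
\begin{proof}
The annotation begins with four items:
\begin{itemize}
\item[(a)] a set $C$ of landmarks and a set $W$ of links, each of size at most
$K$;
\item[(b)] a set $S\subseteq C$ of at most $1+K/\ell$ hubs, and a root
$c_0\in S$;
\item[(c)] a map $\pi:S\setminus\{c_0\}\to S$;
\item[(d)] a row number in $[R]$ for each link in $W$ and each landmark other
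than $c_0$.
\end{itemize}
Bob rejects unless iterating $\pi$ takes every hub to $c_0$, and each row
contains at most $n/R+\ell$ links.

For $c\in C\setminus\{c_0\}$, a \emph{chain for $c$} is a sequence
$e_1,\dots,e_j$ of links of $W$, with $1\le j\le\ell$ and all in the row of
$c$, such that
\[
\tail(e_1)=c,\qquad
\head(e_i)=\tail(e_{i+1})\in C\setminus S\ \ (i<j),\qquad
\head(e_j)\in S .
\]
If $c$ is a hub, we further require $\head(e_j)=\pi(c)$. Let $N(c)$ be the
number of chains for $c$, and put
\[
Z=|\{u\in[n]:\lead(u)=0\}|+\sum_{c\in C\setminus\{c_0\}}(N(c)-1)^2 .
\]
The rest of the protocol certifies that $Z=0$.

For soundness, suppose $Z=0$. Every vertex is then connected to a landmark,
and every landmark other than $c_0$ has a chain. Each link of a chain has two
nonzero ends, which lie in one component. Hence every landmark is connected to
a hub, and every hub $c\ne c_0$ is connected to $\pi(c)$. By Bob's check on
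$\pi$, all vertices are connected to $c_0$.

For completeness, suppose $G$ is connected, so that every vertex is large.
$\helper$ takes $C$ and the tree from Lemma~\ref{lem:landmarks}, with root
$c_0$, and sets $W=\{e_c:c\in C\setminus\{c_0\}\}$. It takes $S$ and the
pieces from Lemma~\ref{lem:pieces}, and lets $\pi(c)$ be the nearest proper
ancestor of $c$ in $S$. It places the pieces one at a time in a least loaded
row, giving each $e_c$ the row of $c$. No row receives more than $n/R+\ell$
links. Since $e_c$ is the only link of $W$ with tail $c$, a chain must follow
the tree upward and stop at the first hub it reaches. By
Lemma~\ref{lem:pieces}, this path has at most $\ell$ links and stays in one
row. Thus $N(c)=1$ for all $c$, and $Z=0$.

It remains to certify that $Z=0$. For any annotation,
$N(c)\le\ell n^\ell$, and so $0\le Z<n^{2\ell+2}$. Fix a prime
$p\in(n^{2\ell+2},2n^{2\ell+2})$. It suffices to test $Z$ modulo $p$, and a
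field element has $O(\ell^2)$ bits. Fix also a partition of $[n]$ into sets
$V_1,\dots,V_R$ of size at most $\lceil n/R\rceil$. Let list $r$ consist of
the links of $W$ in row $r$, followed by the links $(u,\alpha)$ for
$u\in V_r$. Pad each list with arbitrary links to length
$g=2\lceil n/R\rceil+\ell$.

Let $Z_r$ be the part of $Z$ contributed by the vertices in $V_r$ and the
landmarks in row $r$. We express it as a polynomial in the bits of $E_r$. For
$u\in V_r$, the event $\lead(u)=0$ depends on the $\ell$ bits of the tail of
$(u,\alpha)$. For $c$ in row $r$, whether a fixed sequence of at most $\ell$
links from that row is a chain for $c$ depends on at most $2\ell^2$ bits of
$E_r$. Summing the multilinear extensions of these indicators over all
sequences gives a polynomial of degree at most $2\ell^2$ for $N(c)$. Therefore
$Z_r\equiv\Psi_r(E_r)\pmod p$, where $\Psi_r$ has degree at most
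$\Delta=4\ell^2$ and is determined by the annotation.

Theorem~\ref{thm:sim} now gives a polynomial $P$ of degree
$O(n^{3/4}\ell^2)$ with $\sum_r P(r)\equiv Z$, to which we apply
Lemma~\ref{lem:poly}.

The players exchange $4kg\ell$ field elements, so $\vcost=O(n\ell^4/R)$. Item
(a) takes $O(K\log k)$ bits, items (b) and (c) take $O(K+\ell)$, and item (d)
takes $O(K\log R)$. The polynomial takes $O(n^{3/4}\ell^4)=o(K)$ bits. As
$k\le R$, the $\hcost$ is $O(K\log R)$, which is the stated bound.
\end{proof}

\begin{corollary}\label{cor:main}
There is a valid $(\mu(n),\,n/\log^2 n)$ protocol for connectivity. In
particular, connectivity and its complement both have Merlin--Arthur
communication complexity $o(n)$.
\end{corollary}
\begin{proof}
For positive answers use Theorem~\ref{thm:main} with $k=k_0$ and $R=\ell^6$.
For negative answers use Theorem~\ref{thm:oneway}.
\end{proof}

Two other settings of the parameters in Theorem~\ref{thm:main} keep the total
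cost at $o(n)$:
\begin{itemize}
\item With $k=\lceil(\log\log n)^2\rceil$ and $R=\ell^6$, only
$O((\log\log n)^2)$ messages are exchanged.
\item With $k=k_0$ and $\log R=\lfloor\log n/(\log\log n)^3\rfloor$, the
$\hcost$ is $O(n/\log\log n)$ and the $\vcost$ is
$n/2^{\Omega(\log n/(\log\log n)^3)}$.
\end{itemize}

\section{A Problem Immune to Annotation}\label{sec:immune}
We now turn to data streams. In a \emph{prescient} protocol \cite{CCMT}, a
verifier with $v$ bits of memory makes one pass over the input. $\helper$ may
insert up to $h$ bits of annotation anywhere, with knowledge of the entire
stream. Some annotation must yield the right answer with probability at least
$2/3$, and none may yield a wrong answer with probability above $1/3$. Let
$\stream(F)$ be the space needed to compute $F$ with error $1/3$ and no
helper. Thaler \cite{survey} asks for an explicit $F$ such that, for every
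$\delta>0$, no prescient protocol has both $h$ and $v$ in
$O(\stream(F)^{1-\delta})$.

Our function is essentially the check that the verifier makes in the
inner-product and matrix-vector protocols of \cite{AW,CMT}. If annotation
could make that check much cheaper, those protocols would beat their own lower
bounds. Ghosh and Shah \cite{GS}, following \cite{CCGT,Thaler}, reason in this
way about {\sc index}. That problem is easy for a prescient helper, whereas
inner product is not.

\begin{definition}
The stream lists the coefficients of polynomials $a_1,\dots,a_s\in\F_2[t]$,
then those of $b_1,\dots,b_s\in\F_2[t]$, all of degree less than $s$. It ends
with a polynomial $c\in\F_2[t]$ of degree less than $2s-1$, for a total of
$m=2s^2+2s-1$ bits. The function $F$ is $1$ if $\sum_j a_jb_j=c$, and $0$
otherwise.
\end{definition}

\begin{theorem}\label{thm:immune}
We have $\stream(F)=O(s\log s)$. Moreover, every prescient protocol for $F$
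satisfies $(s+h\log s)(v+1)=\Omega(s^2)$. Consequently
\[
\max(h,v)=\Omega\big(s/\sqrt{\log s}\big)
=\Omega\big(\stream(F)/\log^{3/2}s\big).
\]
\end{theorem}
\begin{proof}
For the upper bound, pick a random $\xi$ in a field of characteristic $2$ and
size between $6s$ and $12s$. Store the $s$ fingerprints $a_j(\xi)$, accumulate
$\sum_j a_j(\xi)b_j(\xi)$ as the $b_j$ arrive, and compare with $c(\xi)$. A
false identity passes with probability at most $1/3$.

For the lower bound, let $x=(a_j)_j$ and $y=(b_j)_j$ be uniformly random
strings of $s^2$ bits each. For each pair $(x,y)$, complete the stream with
$c=\sum_j a_jb_j$, and choose an annotation that makes the verifier output $1$
with probability at least $2/3$. Counting the positions of the inserted bits,
there are at most $(2m+3)^h$ annotations. Put
$\lambda=2s+\lceil h\log(2m+3)\rceil$. Some single choice of $c$ and
annotation is then shared by a set $T$ of pairs of density at least
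$2^{-\lambda}$. Fix this choice.

Let $\sigma(x,y)=1$ if $\sum_j a_jb_j$ and $c$ have the same coefficient of
$t^{s-1}$, and $\sigma(x,y)=-1$ otherwise. The first of these coefficients is
the inner product modulo $2$ of $x$ with a fixed reordering of $y$. So
$\sigma$ is a Hadamard matrix, and Lindsey's lemma gives
$|\mathbb{E}[\sigma\cdot\mathbf{1}_{X\times Y}]|\le2^{-s^2/2}$ for every
rectangle $X\times Y$. Note that $\sigma=1$ on $T$, and that $F=0$ wherever
$\sigma=-1$.

Run $\kappa=O(\lambda)$ independent copies of the verifier with the fixed $c$
and annotation, and accept if most of them output $1$. By a Chernoff bound, we
can choose $\kappa$ so that pairs in $T$ are accepted with probability at
least $3/4$, and pairs with $\sigma=-1$ with probability at most
$2^{-\lambda-2}$. Hence
\[
\mathbb{E}[\sigma\cdot\mathbf{1}_{\text{accept}}]
\ge\tfrac34\,2^{-\lambda}-2^{-\lambda-2}=2^{-\lambda-1}.
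\]
Fix the coins so that this inequality still holds. The accepted pairs now form
at most $2^{\kappa v}$ disjoint rectangles, one for each joint memory state
after $x$ has been read. Thus $2^{\kappa v-s^2/2}\ge2^{-\lambda-1}$, which
gives $\lambda(v+1)=\Omega(s^2)$.
\end{proof}

Since $(s\log s)^{1-\delta}=o(s/\sqrt{\log s})$ for every $\delta>0$, the
function $F$ has the property Thaler asked for. Taking $h=0$ shows that
$\stream(F)=\Omega(\sqrt m)$, so the costs involved are polynomial in the
length of the stream.

\section{Conclusion and Future Directions}
A helper can convince two players that their graph is connected, disconnected,
bipartite or not bipartite with $o(1)$ bits per vertex in total. As in
\cite{CMT}, the certificates use vertex labels, but ours are checked without
being sent or computed by the players.

Several questions remain. The first is whether a one-way protocol can certify
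a connected graph at cost $o(n)$ when the helper sees no coins. The second is
whether the cost can be brought down to $n^{1-\varepsilon}$. Both of our
checks pay a factor exponential in the number of successive probes, which
limits the search around each vertex to about $\log n$ steps. The third is
whether a streaming verifier can match our bounds. Alice uses her whole input
to form $\alpha$, so our graph protocols do not directly give one.

Finally, Theorem~\ref{thm:immune} compares annotated with ordinary streaming,
and does not exceed the square root of the input length. An explicit lower
bound beyond that level is still unknown.

\end{document}
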